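\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\bd}{\partial}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}

\title[Boundary area rigidity of the Euclidean ball]{Boundary area rigidity of the Euclidean ball and a sharp volume inequality in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth metric conformal to the Euclidean metric on the unit three-ball is Euclidean if every round circle in the boundary spans the Euclidean least area. No closeness, analyticity or simplicity is assumed. This follows from a sharp upper bound for the volume of a Riemannian three-ball in terms of these least areas. The bound also shows that the Euclidean ball is the unique volume maximizer among strictly mean convex balls with the same least areas.
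\end{abstract}

\maketitle

\section{Introduction}

The boundary rigidity problem of Michel \cite{Mic} asks whether a simple Riemannian metric on a ball is determined by the distances between boundary points. The answer is affirmative within a conformal class, by work that began with Mukhometov \cite{Muk}. It is also affirmative for Euclidean domains by Gromov \cite{Gro}, and in dimension two by Pestov and Uhlmann \cite{PU}. A basic tool is Santal\'o's formula, which computes the volume of a simple metric from its boundary distances. Croke \cite{Cro} showed that conformal rigidity follows from this formula and H\"older's inequality.

In dimension $3$, one can replace pairs of points by closed curves, and distances by least areas. Let $(B,\delta)$ be the closed unit ball of $\mb R^3$ with its Euclidean metric. The oriented round circles in $\bd B$ are
\[ C_a:=\{x\in\bd B: x\cdot\nu=t\},\qquad a=(\nu,t)\in A:=\mb S^2\times(-1,1). \]
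For a smooth Riemannian metric $g$ on $B$, define the {\em least area function}
\begin{equation}\label{Eq: least area}
W_g(a):=\inf\{\mathbf M_g(T): T\mbox{ is an integral $2$-current in $B$ with }\bd T=C_a\},
\end{equation}
where $\mathbf M_g$ is the mass. Thus $W_\delta=\pi(1-t^2)$. Both $W_g$ and a conformal factor are functions of three variables, and the {\em boundary area rigidity problem} asks whether $W_g$ determines $g$ in its conformal class.

Alexakis, Balehowsky and Nachman \cite{ABN} recovered metrics that are nearly Euclidean, or sufficiently thin or straight, from the least areas of an infinite-dimensional family of curves. They also sketched a global result, for such data, under a foliation hypothesis. Busch, Liimatainen, Salo and Tzou \cite{BLST} treated conformal perturbations of analytic metrics. For three-parameter families of curves, such as the round circles, Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} recently introduced the class of {\em area simple} metrics. Within this class, they obtained local rigidity results for conformal factors that are small in $C^{14}$, and global rigidity for real analytic conformal factors. To our knowledge, the global problem for smooth conformal factors has remained open even for the Euclidean ball. Our first result settles it in that case, with no simplicity assumption.

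\begin{theorem}\label{Main Thm: rigidity}
Let $\varphi\in C^\infty(B)$ and $g=e^{2\varphi}\delta$. If $W_g=W_\delta$, then $\varphi\equiv0$.
\end{theorem}

The difficulty is the lack of a Santal\'o formula for minimal surfaces. Our second result is a sharp inequality that takes its place. It holds in every conformal class, and it involves the wave operator
\[ \Box:=\Delta_\nu-(1-t^2)\bd_t^2 \]
on $A$, where $\Delta_\nu$ is the Laplacian of the unit sphere $\mb S^2$.

\begin{theorem}\label{Main Thm: volume}
Let $g$ be a smooth metric on $B$ with strictly mean convex boundary, and suppose that $W_g\in C^2(A)$. Then $\Box W_g\geq0$, and
\begin{equation}\label{Eq: volume inequality}
\Vol(B,g)\leq\frac14\int_A\left(\frac{\Box W_g}{2\pi}\right)^{3/2}\frac{d\nu\,dt}{\sqrt{1-t^2}}.
\end{equation}
Equality holds if and only if there is an isometry from $(B,g)$ onto a round ball in $\mb R^3$ that maps every $C_a$ to a circle.
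\end{theorem}

\begin{remark}
By Theorem \ref{Thm: smooth family}, the condition $W_g\in C^2(A)$ holds if and only if each $C_a$ bounds exactly one least area surface and this surface is strictly stable. These surfaces are then discs. They form a {\em Zoll family}, in the sense that each oriented tangent plane at an interior point is tangent to exactly one of them (Proposition \ref{Prop: Crofton}). So the simplicity that we need can be read off from the data.
\end{remark}

For $W_g=W_\delta$, the right side of \eqref{Eq: volume inequality} is $4\pi/3$. This gives rigidity beyond the conformal class.

\begin{corollary}\label{Cor: volume rigidity}
Let $g$ be a smooth metric on $B$ with strictly mean convex boundary and $W_g=W_\delta$. Then $\Vol(B,g)\leq 4\pi/3$. Equality holds if and only if $g$ is the pull-back of $\delta$ by a diffeomorphism of $B$ that fixes $\bd B$ pointwise.
\end{corollary}

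In the Euclidean conformal class, we also obtain a global stability estimate. Let
\[ \Phi(y):=2y^{3/2}-3y+1=(\sqrt y-1)^2(2\sqrt y+1),\qquad y\geq0. \]

\begin{corollary}\label{Cor: stability}
If $g=e^{2\varphi}\delta$ satisfies the hypotheses of Theorem \ref{Main Thm: volume}, then
\[ \int_B\Phi(e^{2\varphi})\,dx\leq\frac14\int_A\Phi\left(\frac{\Box W_g}{\Box W_\delta}\right)(1-t^2)\,d\nu\,dt. \]
\end{corollary}

Our starting point is the idea behind Wang's weighted Crofton formula for surface Zoll metrics on $RP^3$ \cite[\S4]{Wang}. The three Jacobi fields that come from the family have no critical zeros, and neither do their nontrivial linear combinations. Hence the incidence manifold is diffeomorphic to the bundle of tangent planes, and the natural measure on that bundle can be pulled back. This expresses the volume as an integral over the family, with a weight on each surface. The weight is the Wronskian of the three Jacobi fields, and it is not given by the data.

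The new ingredient is a sharp bound for the integral of this Wronskian by a boundary flux (Proposition \ref{Prop: three fields}). The bound does not depend on the potential of the Jacobi operator. We prove it first for three Poisson kernels, by an explicit calibration, and then in general by the Cauchy--Schwarz inequality. Because the boundary curves are round circles, the flux is exactly $\Box W_g$ (Lemma \ref{Lem: wave}).

Several other ideas have earlier sources. Rad\'o's nodal argument \cite{Rado} replaces the eigenfunction argument of \cite{Wang}. The passage from differentiability of $W_g$ to foliations follows a principle known for the stable norm, see \cite{CGN}. The integral of the Wronskian is an affine area, and our calibration is an instance of the concavity of affine area used by Calabi \cite{Cal} and Trudinger--Wang \cite{TW} (Remark \ref{Rem: affine area}). Wave operators on the space of round spheres, and second order inequalities for entropies or least areas of circles, also appear in physics \cite{dB,CH}.

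Corollary \ref{Cor: volume rigidity} is the boundary counterpart of a question of Marques--Neves--Sun \cite{MNS} and Nguyen \cite{Ngu}: is a flat torus determined by its volume and its least areas in codimension one? They proved this near flat metrics, and on $T^3$ under a free circle symmetry, respectively. We do not settle that question here. Nor do we treat conformal rigidity for non-Euclidean background metrics.

\section{Preliminaries}

We use the following notation:
\begin{itemize}
\item $B^\circ$ is the interior of $B$, and $SB^\circ$ is the unit tangent bundle of $(B^\circ,g)$;
\item $\mb D\subset\mb C$ is the open unit disc, and $\bd\mb D$ carries the arc length measure;
\item $\eta$ is the outward unit conormal of a surface with boundary;
\item $L_\Sigma=\Delta_\Sigma+|\II|^2+\Ric(N,N)$ is the Jacobi operator of a minimal surface $\Sigma$ with unit normal $N$ and second fundamental form $\II$;
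\item $\Sigma$ is {\em strictly stable} if the first Dirichlet eigenvalue of $-L_\Sigma$ is positive.
\end{itemize}
The {\em Wronskian} of three functions on an oriented Riemannian surface is
\[ J(u_1,u_2,u_3):=\det\begin{pmatrix}u_1&u_2&u_3\\ e_1u_1&e_1u_2&e_1u_3\\ e_2u_1&e_2u_2&e_2u_3\end{pmatrix}, \]
where $e_1,e_2$ is a positive orthonormal frame. Its product with the area form is conformally invariant.

\subsection{Least area surfaces}
The infimum in \eqref{Eq: least area} is attained \cite{Fed}. We call a current attaining it a {\em minimizer for $a$}. The following facts are standard.

\begin{proposition}\label{Prop: minimizers}
Suppose that $\bd B$ is strictly mean convex for $g$.
\begin{itemize}
\item[(i)] Every minimizer for $a$ is a smooth, connected, embedded surface $\Sigma$ of multiplicity one. It satisfies $\Sigma\cap\bd B=\bd\Sigma=C_a$ and meets $\bd B$ transversally.
\item[(ii)] If $a_j\to a$ in $A$, then any sequence of minimizers for $a_j$ has a subsequence that converges smoothly, up to the boundary, to a minimizer for $a$.
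\end{itemize}
\end{proposition}

Indeed, extend $g$ to a slightly larger ball, so that the added collar is foliated by strictly mean convex spheres. By the maximum principle \cite{Whi}, minimizers in the larger ball lie in $B^\circ\cup C_a$. Then (i) follows from interior regularity \cite{Fed}, boundary regularity \cite{HS,Ste} and the Hopf lemma. Part (ii) follows from compactness and Allard's theorems \cite{All1,All2}.

\subsection{Variations of the boundary circle}\label{Subsec: variations}
It is convenient to use homogeneous parameters $(\xi,t)\in\mb R^3\times\mb R$, with $|t|<|\xi|$, for the circle $\{x\in\bd B:x\cdot\xi=t\}$. Write
\[ (\bd_1,\bd_2,\bd_3,\bd_4):=(\bd_{\xi_1},\bd_{\xi_2},\bd_{\xi_3},\bd_t),\qquad(\epsilon_1,\epsilon_2,\epsilon_3,\epsilon_4):=(1,1,1,-1). \]
A function $W$ on $A$ extends by $W(\xi,t):=W(\xi/|\xi|,t/|\xi|)$. In polar coordinates, the radial part of $\Delta_\xi W$ at $|\xi|=1$ is $t^2\bd_t^2W$. Hence
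\begin{equation}\label{Eq: homogeneous wave}
\Box W=\sum_{i=1}^4\epsilon_i\bd_i^2W\qquad\mbox{at }|\xi|=1.
\end{equation}

Let $\Sigma$ be a minimizer for $a=(\nu,t)$ as in Proposition \ref{Prop: minimizers}. Choose $N$ to point into the component of $B\setminus\Sigma$ that contains $\nu$. By transversality, there is a vector field $Z$ on $B$, tangent to $\bd B$, with $\lambda:=g(Z,N)>0$ on $\Sigma$. Then $\nu\cdot Z>0$ on $C_a$. The flow $X(x,z)$ of $Z$ identifies a neighborhood of $\Sigma$ with the product of $\Sigma$ and an interval. The graph $\{z=U(x)\}$ has area
\begin{equation}\label{Eq: graph area}
\int_\Sigma F(x,U,\nabla U)\,d\vol_\Sigma,\qquad\mbox{where }F_{pp}(x,0,0)=\lambda^2\,\mathrm{Id}.
\end{equation}
A variation $\dot U$ of $U=0$ has normal speed $\lambda\dot U$. It solves the linearized Euler--Lagrange equation exactly when $L_\Sigma(\lambda\dot U)=0$.

Each circle near $C_a$ is the graph over $C_a$ of a function $U$, determined by $G(\xi,t,U)=0$, where $G(\xi,t,z):=\xi\cdot X(x,z)-t$. Thus $\bd_iU=-\bd_iG/G_z$. At the parameter $a$, this gives
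\begin{equation}\label{Eq: boundary values}
\lambda\,(\bd_1U,\bd_2U,\bd_3U,\bd_4U)=\psi\,(-x_1,-x_2,-x_3,1)\quad\mbox{on }C_a,\qquad\psi:=\frac{\lambda}{\nu\cdot Z}>0.
\end{equation}
Differentiating again, we get $G_z\bd_i^2U+2\bd_iG_z\,\bd_iU+G_{zz}(\bd_iU)^2=0$. For $x\in C_a$, we have $\sum_i\epsilon_i(\bd_iG)^2=|X|^2-1=0$ for all $z$, so also $\sum_i\epsilon_i\bd_iG\,\bd_iG_z=0$. Therefore
\begin{equation}\label{Eq: null}
\sum_i\epsilon_i(\bd_iU)^2=0\qquad{\rm and}\qquad\sum_i\epsilon_i\bd_i^2U=0\qquad\mbox{on }C_a.
\end{equation}

\subsection{Schr\"odinger operators on the disc}\label{Subsec: disc}
Let $L=\Delta+V$ with $V\in C^\infty(\overline{\mb D})$, and assume that the first Dirichlet eigenvalue of $-L$ is positive. Then the maximum principle holds, and the Dirichlet problem is solved by
\[ u(z)=\int_{\bd\mb D}\mc P(z,\zeta)u(\zeta)\,d\zeta. \]
The Poisson kernel $\mc P$ is smooth on $\overline{\mb D}\times\bd\mb D$ away from the diagonal. It is positive for $z\in\mb D$ and vanishes for $z\in\bd\mb D\setminus\{\zeta\}$. For distinct $\zeta,\zeta'\in\bd\mb D$, set
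\[ K(\zeta,\zeta'):=-\bd_\eta\mc P(\cdot,\zeta')(\zeta). \]
This kernel is positive by the Hopf lemma, and symmetric because the Green function is. If $V\equiv0$, then $K(\zeta,\zeta')=1/(\pi|\zeta-\zeta'|^2)$.

\begin{lemma}\label{Lem: nodal}
Let $u\in C^\infty(\overline{\mb D})$ be a nonzero solution of $Lu=0$. Suppose there are no four points of $\bd\mb D$, in cyclic order, at which $u$ is alternately positive and negative. Then $u$ and $\nabla u$ have no common zero in $\mb D$.
\end{lemma}

\begin{proof}
Suppose $z_0$ is a common zero. The nodal set divides a neighborhood of $z_0$ into at least four sectors of alternating signs \cite{Cheng}. Take four consecutive sectors. By the maximum principle, every component of $\{u\neq0\}\cap\mb D$ reaches a point of $\bd\mb D$ where $u\neq0$.

If two of the four sectors belonged to the same component, a Jordan curve through $z_0$, otherwise contained in that component, would cut off from $\bd\mb D$ a sector of the opposite sign. So the four sectors lie in different components. We can then join $z_0$ to $\bd\mb D$ through them by four arcs that meet only at $z_0$ and end where $u\neq0$. The endpoints contradict the hypothesis.
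\end{proof}

\section{A sharp inequality for three Jacobi fields}

Throughout this section, $L=\Delta+V$ is as in \S\ref{Subsec: disc}. We begin with three Poisson kernels.

\begin{lemma}\label{Lem: three kernels}
Let $\zeta_1,\zeta_2,\zeta_3\in\bd\mb D$ be distinct, $P_i:=\mc P(\cdot,\zeta_i)$, and $K_{ij}:=K(\zeta_i,\zeta_j)$. Then
\[ \int_{\mb D}|J(P_1,P_2,P_3)|\leq\frac{3}{2\sqrt\pi}\sqrt{K_{12}K_{23}K_{31}}. \]
If equality holds, then $V=0$ at every point of $\mb D$ where $J(P_1,P_2,P_3)\neq0$.
\end{lemma}

\begin{proof}
We may assume that $\zeta_1,\zeta_2,\zeta_3$ are in counterclockwise order. Let $I_i\ni\zeta_i$ be disjoint closed arcs. Let $h_i\geq0$ be a smooth function supported in $I_i$ that is positive in the interior of $I_i$, first increasing and then decreasing. Denote by $P,Q,R$ the solutions with boundary values $h_1,h_2,h_3$, and put
\[ J:=J(P,Q,R),\qquad\kappa_{ij}:=\iint K(\zeta,\zeta')h_i(\zeta)h_j(\zeta')\,d\zeta\,d\zeta'\quad(i\neq j). \]
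We scale $h_1$ so that $\kappa_{12}=\pi$, and we identify $2$-forms on $\mb D$ with functions.

\medskip
\noindent{\bf Step 1.} {\it Conjugate functions.}

Since $P,Q,R$ solve the same equation, there are $b,c\in C^\infty(\overline{\mb D})$ with
\[ db=P*dR-R*dP,\qquad dc=Q*dP-P*dQ, \]
where $*du=u_x\,dy-u_y\,dx$. Let $s:=Q/P$ and $\tau:=R/P$ in $\mb D$. Then $db=P^2*d\tau$ and $dc=-P^2*ds$, so
\begin{equation}\label{Eq: two-forms}
ds\wedge d\tau=P^{-3}J,\qquad db\wedge dc=PJ,\qquad ds\wedge db=dc\wedge d\tau.
\end{equation}

Along $\bd\mb D$, the form $*du$ is $\bd_\eta u$ times arc length. Hence $c$ increases by $\pi$ along $I_1$, decreases by $\pi$ along $I_2$, and is locally constant elsewhere. We normalize $c=0$ on $I_3$. Since $\operatorname{div}(P^{-2}\nabla c)=0$, the strong maximum principle gives $0<c<\pi$ in $\mb D$.

Similarly, $b$ decreases along $I_1$ and is locally constant outside $I_1\cup I_3$. We normalize $b=0$ on $I_2$, so that $b>0$ in the interior of $I_1$. By Stokes' theorem,
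\[ \int_{\mb D}PJ=\int_{\bd\mb D}b\,dc=\int_{I_1}b\,dc>0. \]
Lemma \ref{Lem: nodal} applies to every nontrivial linear combination of $P,Q,R$. So $J$ has no zero in $\mb D$, and therefore $J>0$ there.

\medskip
\noindent{\bf Step 2.} {\it The calibration.}

Define $\theta:\overline{\mb D}\to[0,\pi]$ by $c=\theta-\sin\theta\cos\theta$. It is continuous, and it is smooth in $\mb D$, where $dc=2\sin^2\theta\,d\theta$. In $\mb D$, set
\[ \sigma:=\frac{\sqrt{PQ}}{\sin\theta},\qquad\omega:=6s^{1/2}\cos\theta\,db-2s^{-1/2}\sin^3\theta\,d\tau. \]
Then
\[ d\omega=3s^{-1/2}\cos\theta\,(ds\wedge db-dc\wedge d\tau)+\frac{3s^{1/2}}{\sin\theta}\,db\wedge dc+\frac{\sin^3\theta}{s^{3/2}}\,ds\wedge d\tau. \]
By \eqref{Eq: two-forms} and the inequality of arithmetic and geometric means,
\begin{equation}\label{Eq: calibration}
d\omega=(3\sigma+\sigma^{-3})J\geq4J.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it The boundary term.}

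\begin{claim}\label{Claim: boundary term}
$\displaystyle\lim_{\varepsilon\to0}\int_{|z|=1-\varepsilon}\omega=6\int_{I_3}h_3\sqrt{\bd_\eta P\,\bd_\eta Q}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: boundary term}]
On the circle $|z|=1-\varepsilon$, write $\bd_r$ and a prime for the radial and tangential derivatives. The integrand is $6T_1-2T_2$, where
\[ T_1:=s^{1/2}\cos\theta\,(P\bd_rR-R\bd_rP),\qquad T_2:=s^{-1/2}\sin^3\theta\,\tau'. \]
We use $\lesssim$ and $\approx$ for estimates that are uniform in $\varepsilon$ and in the angle. By smoothness and the Hopf lemma,
\[ P\approx h_1+\varepsilon,\qquad P'=h_1'+O(\varepsilon), \]
and likewise for $Q$ and $R$. Also $\sin^3\theta\lesssim\min\{c,\pi-c\}$. Cover $\bd\mb D$ by closed arcs $\Gamma_1,\Gamma_2,\Gamma_3$ with $\Gamma_i\cap I_j=\emptyset$ for $i\neq j$.

Over $\Gamma_1$, we have $Q\approx R\approx\varepsilon\lesssim P$, so $|T_1|\lesssim(\varepsilon P)^{1/2}\to0$. Since $h_1$ first increases and then decreases, $\min\{c,\pi-c\}\lesssim h_1$ on $\Gamma_1$ itself. As $c$ is Lipschitz, it follows that $\sin^3\theta\lesssim P$. Together with $|\tau'|\lesssim\varepsilon/P^2$, this gives
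\[ |T_2|\lesssim(\varepsilon/P)^{1/2}\lesssim1. \]
Thus $T_2\to0$ where $h_1>0$. Where $h_1=0$, we also have $h_1'=0$. There $s\approx1$, $\tau'=O(1)$ and $\sin\theta\to0$, so again $T_2\to0$.

Over $\Gamma_2$, we have $P\approx R\approx\varepsilon\lesssim Q$. Hence $|T_1|\lesssim\varepsilon^{1/2}$, while $s^{-1/2}$ and $\tau'$ are bounded. Moreover, $s^{-1/2}\to0$ where $h_2>0$, and $\sin\theta\to0$ where $h_2=0$. So $T_2$ is bounded and tends to $0$.

Over $\Gamma_3$, we have $P\approx Q\approx\varepsilon$, and $s\to\bd_\eta Q/\bd_\eta P$ uniformly. Since $c=0$ on $\Gamma_3$ and $|dc|\lesssim P+Q$, we get $c\lesssim\varepsilon^2$. As $|\tau'|\lesssim1/\varepsilon$, it follows that $|T_2|\lesssim\varepsilon$. Finally, $T_1\to h_3\sqrt{\bd_\eta P\,\bd_\eta Q}$ uniformly.

The claim follows by dominated convergence.
\end{proof}

Note that $\int_{I_3}h_3|\bd_\eta P|=\kappa_{31}$ and $\int_{I_3}h_3|\bd_\eta Q|=\kappa_{23}$. By \eqref{Eq: calibration}, Claim \ref{Claim: boundary term} and the Cauchy--Schwarz inequality,
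\begin{equation}\label{Eq: bump inequality}
\int_{\mb D}(3\sigma+\sigma^{-3})J\leq6\sqrt{\kappa_{23}\kappa_{31}}.
\end{equation}

\medskip
\noindent{\bf Step 4.} {\it Passage to the Poisson kernels.}

Let $m:=\pi/K_{12}$. Shrink the arcs $I_i$ to the points $\zeta_i$, keeping $\kappa_{12}=\pi$ and $\int h_2=\int h_3=1$. Then $(P,Q,R)\to(mP_1,P_2,P_3)$ smoothly on compact subsets of $\mb D$, while $\kappa_{23}\to K_{23}$ and $\kappa_{31}\to mK_{31}$.

Along a subsequence, the functions $c$ also converge smoothly on compact subsets. We keep the same letters for the limits. The limit $c$ takes values in $[0,\pi]$, and it is nonconstant because $P_1$ and $P_2$ are not proportional. So $0<c<\pi$ by the strong maximum principle, and $\theta$ and $\sigma$ converge as well. Fatou's lemma in \eqref{Eq: bump inequality} yields
\[ \int_{\mb D}(3\sigma+\sigma^{-3})\,|J(P_1,P_2,P_3)|\leq\frac6{\sqrt\pi}\sqrt{K_{12}K_{23}K_{31}}, \]
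which proves the inequality.

If equality holds, then $PQ=\sin^2\theta$ on the open set where $J(P_1,P_2,P_3)\neq0$. There, the identity $2\sin^2\theta\,d\theta=-PQ*d\log s$ becomes $d\theta=*d\ell$, with $\ell:=-\frac12\log s$. So $\ell+i\theta$ is holomorphic, and $P=e^\ell\sin\theta$ is harmonic. Since $LP=0$ and $P>0$, we conclude that $V=0$ on this set.
\end{proof}

\begin{remark}\label{Rem: affine area}
By Lelieuvre's classical formula, $(P,Q,R)$ is the affine conormal of a locally convex surface in $\mb R^3$ with affine area $\int J$. Up to sign, $b$ and $c$ are two of its coordinates. The case $V=0$ corresponds to affine maximal surfaces, whose maximizing property was studied in \cite{Cal,TW}. The form $\omega$ calibrates the one generated by three harmonic Poisson kernels. We do not use this interpretation in the proofs.
\end{remark}

\begin{proposition}\label{Prop: three fields}
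Let $\rho:\bd\mb D\to(0,\infty)$ and $w:\bd\mb D\to\bd\mb D$ be smooth. Let $f_0,f_1,f_2$ be the real solutions of $Lf_j=0$ with $f_0=\rho$ and $f_1+if_2=\rho w$ on $\bd\mb D$. Define the flux
\[ \mc F:=\int_{\bd\mb D}\big(f_1\bd_\eta f_1+f_2\bd_\eta f_2-f_0\bd_\eta f_0\big). \]
Then $\mc F\geq0$, and
\begin{equation}\label{Eq: three fields}
\int_{\mb D}|J(f_0,f_1,f_2)|\leq\pi\left(\frac{\mc F}{2\pi}\right)^{3/2}.
\end{equation}
If $w$ is a diffeomorphism and equality holds, then $V\equiv0$, and $w$ or $\bar w$ is a M\"obius transformation.
\end{proposition}

\begin{proof}
Define the symmetric kernel
\[ k(\zeta,\zeta'):=\sqrt{K(\zeta,\zeta')\rho(\zeta)\rho(\zeta')}\;|w(\zeta)-w(\zeta')|, \]
and let $\|k\|$ be its norm in $L^2(\bd\mb D\times\bd\mb D)$. For fixed $\zeta\in\bd\mb D$, the solution
\[ u:=f_0(\zeta)f_0-f_1(\zeta)f_1-f_2(\zeta)f_2 \]
has the nonnegative boundary values $\frac12\rho(\zeta)\rho(\zeta')|w(\zeta)-w(\zeta')|^2$, and $u(\zeta)=0$. Fatou's lemma in the Poisson formula gives
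\[ -\bd_\eta u(\zeta)=\lim_{\varepsilon\to0}\frac{u((1-\varepsilon)\zeta)}{\varepsilon}\geq\frac12\int_{\bd\mb D}k(\zeta,\zeta')^2\,d\zeta'. \]
Integrating in $\zeta$, we obtain
\begin{equation}\label{Eq: flux}
\|k\|^2\leq2\mc F.
\end{equation}

Write $f:=(f_0,f_1,f_2)$. The Poisson formula and the multilinearity of the determinant give
\begin{equation}\label{Eq: Cauchy-Binet}
J(f)=\frac16\iiint\det\big(f(\zeta_1),f(\zeta_2),f(\zeta_3)\big)\,J(P_1,P_2,P_3)\,d\zeta_1d\zeta_2d\zeta_3
\end{equation}
in $\mb D$, where $P_i=\mc P(\cdot,\zeta_i)$. The area of a triangle inscribed in the unit circle is a quarter of the product of its sides. So, with $\rho_i:=\rho(\zeta_i)$ and $w_i:=w(\zeta_i)$,
\[ \big|\det\big(f(\zeta_1),f(\zeta_2),f(\zeta_3)\big)\big|=\tfrac12\rho_1\rho_2\rho_3\,|w_1-w_2|\,|w_2-w_3|\,|w_3-w_1|. \]
Let $\mu(\zeta):=\|k(\zeta,\cdot)\|_{L^2}$. By Lemma \ref{Lem: three kernels} and two applications of the Cauchy--Schwarz inequality,
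\begin{align*}
8\sqrt\pi\int_{\mb D}|J(f)|&\leq\iiint k(\zeta_1,\zeta_2)\,k(\zeta_2,\zeta_3)\,k(\zeta_3,\zeta_1)\\
&\leq\iint k(\zeta_1,\zeta_2)\,\mu(\zeta_1)\mu(\zeta_2)\leq\|k\|^3.
\end{align*}
Together with \eqref{Eq: flux}, this proves \eqref{Eq: three fields}.

Now suppose that $w$ is a diffeomorphism and equality holds. Then equality holds in Lemma \ref{Lem: three kernels} for almost every triple. Fix $z\in\mb D$. An affine function changes sign at most twice on a circle, so $J(f)(z)\neq0$ by Lemma \ref{Lem: nodal}. By \eqref{Eq: Cauchy-Binet}, $J(P_1,P_2,P_3)(z)\neq0$ for a set of triples of positive measure. Hence $V(z)=0$.

Equality in the last Cauchy--Schwarz inequality means that $k(\zeta,\zeta')$ is a constant multiple of $\mu(\zeta)\mu(\zeta')$ almost everywhere. By the formula for $K$ when $V\equiv0$, the quotient $|w(\zeta)-w(\zeta')|/|\zeta-\zeta'|$ then has the form $\tilde\mu(\zeta)\tilde\mu(\zeta')$. So $w$ preserves the absolute values of cross-ratios, and $w$ or $\bar w$ is a M\"obius transformation.
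\end{proof}

\section{Zoll families of least area discs}

In this section, $g$ is a smooth metric on $B$ with strictly mean convex boundary, and $W:=W_g$.

\subsection{Smoothness of the family}

\begin{theorem}\label{Thm: smooth family}
The function $W$ is $C^2$ if and only if every $a\in A$ has a unique minimizer $\Sigma_a$ and this minimizer is strictly stable. In that case, each $\Sigma_a$ is a disc, and $\Sigma_a$ depends smoothly on $a$.
\end{theorem}

\begin{proof}
In Steps 1 and 2, we assume that $W$ is $C^2$, and we fix $a=(\nu,t)$.

\medskip
\noindent{\bf Step 1.} {\it The minimizer for $a$ is unique.}

Let $\Sigma$ be a minimizer for $a$. Denote by $\beta:C_a\to(0,\pi)$ the angle between $\Sigma$ and the cap $\{x\in\bd B:x\cdot\nu>t\}$. Let $v>0$ be the normal speed in $(\bd B,g)$ of the circles $C_{(\nu,t+h)}$ at $h=0$. Deform $\Sigma$ through surfaces bounded by these circles. Their areas are at least $W(\nu,t+h)$, with equality at $h=0$. The first variation formula then gives
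\begin{equation}\label{Eq: first variation}
\bd_tW(a)=-\int_{C_a}v\cos\beta.
\end{equation}

Suppose there are two distinct minimizers. Each is the relative boundary of a region containing the cap. By submodularity of the perimeter, the intersection and the union of these regions are also bounded by minimizers. We thus obtain distinct, ordered minimizers, whose angles satisfy $\beta\leq\beta'$. By \eqref{Eq: first variation}, $\beta\equiv\beta'$. The Hopf lemma and the strong maximum principle then force the two connected surfaces to coincide, a contradiction.

\medskip
\noindent{\bf Step 2.} {\it The minimizer $\Sigma=\Sigma_a$ is strictly stable.}

Otherwise, there is a function $\chi$, positive in the interior of $\Sigma$, with $L_\Sigma\chi=0$ and $\chi|_{C_a}=0$. We use the graphs of \S\ref{Subsec: variations}. Choose a smooth family $U_h$, with $U_0=0$, whose graphs are bounded by $C_{(\nu,t+h)}$. Let $E(\varepsilon,h)$ be the area of the graph of $U_h+\varepsilon\chi/\lambda$, minus $W(\nu,t+h)$.

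Then $E$ is a nonnegative $C^2$ function with $E(0,0)=0$ and $\bd_\varepsilon^2E(0,0)=0$. Hence $\bd_\varepsilon\bd_hE(0,0)=0$. On the other hand, integration by parts, using \eqref{Eq: graph area} and \eqref{Eq: boundary values}, gives
\[ \bd_\varepsilon\bd_hE(0,0)=\int_{C_a}\psi\,\bd_\eta\chi. \]
This is negative by the Hopf lemma, a contradiction.

\medskip
\noindent{\bf Step 3.} {\it If all minimizers are unique and strictly stable, then they form a smooth family of discs.}

By the implicit function theorem, each circle near $C_a$ bounds a unique minimal graph close to $\Sigma_a$, and this graph depends smoothly on the circle. By Proposition \ref{Prop: minimizers}(ii), these graphs are the minimizers. So the family is smooth, and $W\in C^\infty(A)$.

Comparison with small caps shows that $W\to0$ uniformly as $t\to\pm1$. On the other hand, the monotonicity formula bounds from below the area of any $\Sigma_a$ that meets a given compact set $\mc K\subset B^\circ$. Therefore
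\begin{equation}\label{Eq: proper}
\{a\in A:\Sigma_a\cap\mc K\neq\emptyset\}\mbox{ is compact.}
\end{equation}

Fix $\nu$, and write $\Sigma_a^\circ:=\Sigma_a\cap B^\circ$. The normal speed of $t\mapsto\Sigma_{(\nu,t)}$ is a Jacobi field with boundary values $\psi>0$, so it is positive. Thus the projection
\[ \{(t,p):p\in\Sigma^\circ_{(\nu,t)}\}\to B^\circ \]
is a local diffeomorphism. It is proper by \eqref{Eq: proper}, so it is a covering. Its domain is connected, and hence it is a diffeomorphism. Consequently $\Sigma_a^\circ\times(-1,1)\cong B^\circ$ is simply connected, and $\Sigma_a$ is a disc.
\end{proof}

For the rest of this section, we assume that $W$ is $C^2$. Denote by $N_a$ the unit normal of $\Sigma_a$ chosen in \S\ref{Subsec: variations}.

\subsection{The incidence manifold and a weighted Crofton formula}
Given $a=(\nu,t)$, choose Euclidean coordinates with $\nu=(0,0,1)$, and put $r:=\sqrt{1-t^2}$. Let $f_1,f_2,f_3,f_4$ be the normal speeds of the family at $\Sigma_a$ in the directions $\bd_1,\bd_2,\bd_3,\bd_4$. They are Jacobi fields with the boundary values \eqref{Eq: boundary values}. Since $x_3=t$ on $C_a$, strict stability gives $f_3=-tf_4$. With $f_0:=rf_4$, we have
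\begin{equation}\label{Eq: cone condition}
f_0>0\quad{\rm and}\quad f_1+if_2=f_0w\quad\mbox{on }C_a,\qquad\mbox{where }w:=-\frac{x_1+ix_2}{r}.
\end{equation}
Note that $w$ is a diffeomorphism from $C_a$ onto the unit circle.

Identify $\Sigma_a$ with $\overline{\mb D}$ by a conformal diffeomorphism. The Jacobi equation becomes an equation $Lf=0$ of the type in \S\ref{Subsec: disc}. Both sides of \eqref{Eq: three fields} are conformally invariant, so Proposition \ref{Prop: three fields} applies on $\Sigma_a$.

As in \cite[\S4]{Wang}, we introduce the incidence manifold and its tangent plane map,
\[ \mc I:=\{(a,p):a\in A,\ p\in\Sigma_a^\circ\},\qquad\mc T:\mc I\to SB^\circ,\quad\mc T(a,p):=(p,N_a(p)). \]
The vectors $\bd_4,\bd_1,\bd_2$ form an orthonormal basis of $T_aA$ for the product metric. So the weight
\[ J_a:=|J(f_4,f_1,f_2)|=r^{-1}|J(f_0,f_1,f_2)| \]
does not depend on the choice of coordinates.

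\begin{proposition}\label{Prop: Crofton}
The map $\mc T$ is a diffeomorphism. For every nonnegative $u\in C^0(B)$,
\begin{equation}\label{Eq: Crofton}
\int_A\int_{\Sigma_a}u\,J_a\,d\vol_{\Sigma_a}\,d\nu\,dt=4\pi\int_Bu\,d\vol_g.
\end{equation}
\end{proposition}

\begin{proof}
The Levi-Civita connection splits the tangent space of $SB^\circ$ at $\mc T(a,p)$ into the horizontal space $T_p\Sigma_a\oplus\mb RN_a$ and the vertical space $T_p\Sigma_a$.

If $a$ is fixed and $p$ moves with velocity $e\in T_p\Sigma_a$, then $\mc T$ has velocity $(e,0,\nabla_eN_a)$. If $a$ varies with Jacobi field $f$, and $p$ moves with velocity $fN_a$, then $\mc T$ has velocity $(0,f,-\nabla f)$. Hence $J_a(p)$ is the Jacobian of $\mc T$ with respect to $d\vol_{\Sigma_a}d\nu\,dt$ and the Liouville measure.

By \eqref{Eq: cone condition}, Lemma \ref{Lem: nodal} applies to every nontrivial linear combination of $f_0,f_1,f_2$. So $J_a>0$ on $\Sigma_a^\circ$, and $\mc T$ is a local diffeomorphism. It is proper by \eqref{Eq: proper}. Since $\mc I$ is connected and $SB^\circ$ is simply connected, $\mc T$ is a diffeomorphism. Each fiber of $SB^\circ$ has area $4\pi$, so \eqref{Eq: Crofton} is the change of variables formula.
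\end{proof}

\begin{lemma}\label{Lem: wave}
For every $a\in A$,
\[ \Box W(a)=\int_{C_a}\big(f_1\bd_\eta f_1+f_2\bd_\eta f_2-f_0\bd_\eta f_0\big). \]
\end{lemma}

\begin{proof}
Write the nearby minimizers as graphs of functions $U$ over $\Sigma_a$. They solve the Euler--Lagrange equation of \eqref{Eq: graph area}, so $\bd_iW=\int_{C_a}(F_p\cdot\eta)\,\bd_iU$ for all nearby parameters. Differentiating at $a$ gives
\[ \bd_i^2W=\int_{C_a}\Big((F_p\cdot\eta)\,\bd_i^2U+(F_{pz}\cdot\eta)(\bd_iU)^2+\lambda^2\,\bd_iU\,\bd_\eta(\bd_iU)\Big). \]
Since $f_i=\lambda\bd_iU$, the last term equals $f_i\bd_\eta f_i-\lambda(\bd_\eta\lambda)(\bd_iU)^2$. By \eqref{Eq: homogeneous wave} and \eqref{Eq: null},
\[ \Box W(a)=\sum_{i=1}^4\epsilon_i\int_{C_a}f_i\bd_\eta f_i. \]
The lemma follows from $f_3=-tf_4$ and $f_0=\sqrt{1-t^2}\,f_4$.
\end{proof}

\section{Volume comparison and rigidity}

\begin{proof}[Proof of Theorem \ref{Main Thm: volume}]
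\noindent{\bf Part I.} We first prove the inequality.

By Proposition \ref{Prop: three fields} and Lemma \ref{Lem: wave}, we have $\Box W_g\geq0$ and
\begin{equation}\label{Eq: leafwise}
\int_{\Sigma_a}J_a\,d\vol_{\Sigma_a}\leq\frac{\pi}{\sqrt{1-t^2}}\left(\frac{\Box W_g(a)}{2\pi}\right)^{3/2}\qquad\forall a\in A.
\end{equation}
Integrating over $A$ and taking $u\equiv1$ in \eqref{Eq: Crofton}, we obtain \eqref{Eq: volume inequality}.

\medskip
\noindent{\bf Part II.} Suppose that equality holds in \eqref{Eq: volume inequality}.

By continuity, equality holds in \eqref{Eq: leafwise} for every $a$. Proposition \ref{Prop: three fields} shows that
\begin{equation}\label{Eq: zero potential}
|\II|^2=-\Ric(N_a,N_a)\qquad\mbox{on every }\Sigma_a.
\end{equation}
It also shows that $w$ or $\bar w$ is a M\"obius transformation in the conformal coordinate of $\Sigma_a$.

\begin{claim}\label{Claim: flat}
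The metric $g$ is flat, and every $\Sigma_a$ is totally geodesic.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: flat}]
Fix $p\in B^\circ$, and let $S_p$ be its unit tangent sphere. By Proposition \ref{Prop: Crofton}, each $n\in S_p$ is the normal of a unique $\Sigma_a$. Its second fundamental form $\II_n$ at $p$ is a trace-free symmetric form on $n^\perp=T_nS_p$. This defines a smooth section of a plane bundle over $S_p$ whose Euler number is $\pm4$. By \eqref{Eq: zero potential}, $|\II_n|^2=q(n)$, where $q:=-\Ric_p$ is a nonnegative quadratic form on $T_pB$.

If $q$ has rank $3$, the section has no zeros. If $q$ has rank $2$, it has exactly two zeros. Both are nondegenerate, so each has index $\pm1$. If $q$ has rank $1$, write $q=l^2$ with $l$ linear. Then $\II_n$ vanishes on the regular level set $\{l=0\}$, and $\II_n/l(n)$ is a smooth section of norm one.

Each case contradicts the value of the Euler number. So $\Ric\equiv0$, which in dimension three means that $g$ is flat. Then $\II\equiv0$ by \eqref{Eq: zero potential}.
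\end{proof}

Let $D:(B,g)\to\mb R^3$ be an isometric immersion. It maps each $\Sigma_a$ into a plane $\Pi_a$ that depends smoothly on $a$.

\begin{claim}\label{Claim: round discs}
$D$ maps each $\Sigma_a$ diffeomorphically onto a round disc.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim: round discs}]
The fields $f_0,f_1,f_2$ come from variations through planes. So they are the pull-backs of a basis of the affine functions on $\Pi_a$. By \eqref{Eq: cone condition}, $D|_{C_a}$ is the composition of $w$ with a projective map that takes the unit circle to a bounded conic.

Such a projective map is an affine map precomposed with a projective automorphism of the unit disc. The latter acts on the circle by a M\"obius transformation, possibly followed by a reflection. So we may choose a conformal coordinate $z\in\overline{\mb D}$ on $\Sigma_a$, of either orientation, and identify $\Pi_a$ with $\mb C$, so that
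\[ D(z)=\alpha_0+\alpha_1z+\alpha_2\bar z\qquad\mbox{for }|z|=1. \]
Since $D|_{\Sigma_a}$ is conformal, it is harmonic, and this formula holds on all of $\overline{\mb D}$. Conformality then forces exactly one of $\alpha_1,\alpha_2$ to vanish.
\end{proof}

Take two circles $C,C'\subset\bd B$ that cross at two points. Their images are distinct circles with two common points, so they lie on a sphere or plane $S$. Every other point of $\bd B$ lies on a circle that meets $C\cup C'$ in at least three points. By Claim \ref{Claim: round discs}, the image of that circle lies in $S$.

Thus $D:\bd B\to S$ is a local diffeomorphism. By compactness, $S$ is a sphere and this map is a diffeomorphism. Since $D$ is open on $B^\circ$, it maps $B^\circ$ properly into the open ball bounded by $S$. It is therefore a diffeomorphism onto the closed ball, and it is the required isometry.

\medskip
\noindent{\bf Part III.} Conversely, suppose that such an isometry exists.

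Then each $\Sigma_a$ is a flat round disc, and $f_0,f_1,f_2$ form a basis of its affine functions. In a linear coordinate $z\in\overline{\mb D}$, the quadratic polynomial $f_0^2-f_1^2-f_2^2$ vanishes on $|z|=1$. So $(f_0,f_1,f_2)$ is a constant multiple of a Lorentz transform of $(1,\operatorname{Re}z,\operatorname{Im}z)$.

For the latter triple, both sides of \eqref{Eq: three fields} equal $\pi$. Both sides are Lorentz invariant and homogeneous of degree three. Hence equality holds in \eqref{Eq: leafwise} for every $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: volume rigidity}]
Since $\Box W_\delta=2\pi(1-t^2)$, the right side of \eqref{Eq: volume inequality} equals
\begin{equation}\label{Eq: Euclidean volume}
\frac14\int_A(1-t^2)\,d\nu\,dt=\frac{4\pi}3.
\end{equation}
If equality holds, there is an isometry $D:(B,g)\to(B,\delta)$ that maps boundary circles to circles. So $D|_{\bd B}$ is a M\"obius transformation, possibly orientation reversing. Since $W_g=W_\delta$, it preserves the radii of circles. In particular it preserves great circles, so it is the restriction of an orthogonal map $O$. Then $O^{-1}\circ D$ is an isometry that fixes $\bd B$ pointwise. The converse is clear.
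\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: stability}]
Write $W:=W_g$ and $y:=\Box W/\Box W_\delta\geq0$. Theorem \ref{Main Thm: volume} reads
\begin{equation}\label{Eq: cubic}
\int_Be^{3\varphi}\,dx\leq\frac14\int_Ay^{3/2}(1-t^2)\,d\nu\,dt.
\end{equation}

In \eqref{Eq: first variation}, the length of $C_a$ is $O(r)$ and $v=O(1/r)$, so $\bd_tW$ is bounded. Also $W\to0$ uniformly as $t\to\pm1$. Integrating the identity
\[ \Box W=2W+\Delta_\nu W-\bd_t\big((1-t^2)\bd_tW+2tW\big) \]
therefore gives $\int_A\Box W=2\int_AW$.

The flat disc bounded by $C_a$ is a competitor in \eqref{Eq: least area}. For fixed $\nu$, the integral in $t$ of the $g$-areas of these discs is $\int_Be^{2\varphi}dx$. Averaging over $\nu$, we get
\begin{equation}\label{Eq: quadratic}
\int_Be^{2\varphi}\,dx\geq\frac1{4\pi}\int_AW\,d\nu\,dt=\frac14\int_Ay\,(1-t^2)\,d\nu\,dt.
\end{equation}
Multiply \eqref{Eq: cubic} by $2$ and \eqref{Eq: quadratic} by $-3$, and add them to \eqref{Eq: Euclidean volume}.
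\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Thm: rigidity}]
It is enough to show that $\bd B$ is strictly mean convex for $g$. Indeed, Corollary \ref{Cor: stability} then gives $\int_B\Phi(e^{2\varphi})\,dx\leq0$, and hence $\varphi\equiv0$.

We first check that the minimizer $T$ for a circle $C_a$ of Euclidean radius $r$ lies within distance $O(r)$ of that circle. Take $x\in\spt T$ at Euclidean distance $d>0$ from $C_a$. Let $m(s)$ be the Euclidean mass of $T$ in the Euclidean ball of radius $s$ about $x$.

For almost every $s<d$, the slice of $T$ by the boundary of this ball is a cycle of mass at most $m'(s)$. By the isoperimetric inequality \cite{Fed} and the convexity of $B$, this cycle bounds a current in $B$ of mass $O(m'(s)^2)$. Minimality gives $m(s)\leq Cm'(s)^2$, where $C$ depends only on $\sup|\varphi|$. So $m(d)\geq d^2/(4C)$. Since $\mathbf M_g(T)=\pi r^2$, we get $d=O(r)$.

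Now fix $p\in\bd B$. If $\varphi(p)<0$, then small flat discs near $p$ have $g$-area less than their Euclidean area, contrary to $W_g=W_\delta$. So $\varphi(p)\geq0$.

Suppose next that $\varphi>0$ at all points of $B^\circ$ near $p$. The minimizer $T$ for a small circle around $p$ is supported near $p$, so
\[ \pi r^2=\mathbf M_g(T)\geq\mathbf M_\delta(T)\geq\pi r^2. \]
The second equality forces $T$ to be the flat disc. But the first inequality is strict for that disc, a contradiction. This excludes $\varphi(p)>0$, so $\varphi=0$ on $\bd B$. It then also excludes $\bd_n\varphi(p)<0$, where $n$ is the outward Euclidean unit normal.

The mean curvature of $\bd B$ for $g$ is therefore $e^{-\varphi}(2+2\bd_n\varphi)\geq2$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABN} S. Alexakis, T. Balehowsky, and A. Nachman, {\em Determining a Riemannian metric from minimal areas}, Adv. Math. {\bf 366} (2020), 107025.

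\bibitem{All1} W. K. Allard, {\em On the first variation of a varifold}, Ann. of Math. (2) {\bf 95} (1972), 417--491.

\bibitem{All2} W. K. Allard, {\em On the first variation of a varifold: boundary behavior}, Ann. of Math. (2) {\bf 101} (1975), 418--446.

\bibitem{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe, and G. A. Smith, {\em Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three}, arXiv:2609.29470 (2026).

\bibitem{dB} J. de Boer, M. P. Heller, R. C. Myers, and Y. Neiman, {\em Holographic de Sitter geometry from entanglement in conformal field theory}, Phys. Rev. Lett. {\bf 116} (2016), 061602.

\bibitem{BLST} L. Busch, T. Liimatainen, M. Salo, and L. Tzou, {\em Generalized boundary rigidity and minimal surface transform}, preprint (2025).

\bibitem{Cal} E. Calabi, {\em Hypersurfaces with maximal affinely invariant area}, Amer. J. Math. {\bf 104} (1982), 91--126.

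\bibitem{CH} H. Casini and M. Huerta, {\em Renormalization group running of the entanglement entropy of a circle}, Phys. Rev. D {\bf 85} (2012), 125016.

\bibitem{CGN} A. Chambolle, M. Goldman, and M. Novaga, {\em Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. {\bf 24} (2014), 1447--1489.

\bibitem{Cheng} S. Y. Cheng, {\em Eigenfunctions and nodal sets}, Comment. Math. Helv. {\bf 51} (1976), 43--55.

\bibitem{Cro} C. B. Croke, {\em Rigidity and the distance between boundary points}, J. Differential Geom. {\bf 33} (1991), 445--464.

\bibitem{Fed} H. Federer, {\em Geometric measure theory}, Springer-Verlag, New York, 1969.

\bibitem{Gro} M. Gromov, {\em Filling Riemannian manifolds}, J. Differential Geom. {\bf 18} (1983), 1--147.

\bibitem{HS} R. Hardt and L. Simon, {\em Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. (2) {\bf 110} (1979), 439--486.

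\bibitem{MNS} F. C. Marques, A. Neves, and A. Sun, {\em Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376 (2026).

\bibitem{Mic} R. Michel, {\em Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. {\bf 65} (1981), 71--83.

\bibitem{Muk} R. G. Mukhometov, {\em The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry}, Dokl. Akad. Nauk SSSR {\bf 232} (1977), 32--35.

\bibitem{Ngu} H. Nguyen, {\em Minimal foliations, codimension-one stable norms, and a question of Bangert}, arXiv:2608.18428 (2026).

\bibitem{PU} L. Pestov and G. Uhlmann, {\em Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. (2) {\bf 161} (2005), 1093--1110.

\bibitem{Rado} T. Rad\'o, {\em On the problem of Plateau}, Springer, Berlin, 1933.

\bibitem{Ste} S. Steinbr\"uchel, {\em Boundary regularity of minimal oriented hypersurfaces on a manifold}, ESAIM Control Optim. Calc. Var. {\bf 28} (2022).

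\bibitem{TW} N. S. Trudinger and X.-J. Wang, {\em The affine Plateau problem}, J. Amer. Math. Soc. {\bf 18} (2005), 253--289.

\bibitem{Wang} T. Wang, {\em Rigidity of projective area widths and a weighted Crofton formula on $RP^3$}, arXiv:2609.28310 (2026).

\bibitem{Whi} B. White, {\em The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. {\bf 18} (2010), 421--432.

\end{thebibliography}

\end{document}
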